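\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\al}{\alpha}
\newcommand{\de}{\delta}
\newcommand{\e}{\varepsilon}
\newcommand{\fy}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\te}{\theta}
\newcommand{\ka}{\kappa}
\newcommand{\ga}{\gamma}
\newcommand{\na}{\nabla}
\newcommand{\lec}{\lesssim}
\newcommand{\I}{\infty}
\newcommand{\LR}[1]{{\langle #1 \rangle}}
\newcommand{\EQ}[1]{\begin{equation}\begin{split} #1 \end{split}\end{equation}}
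\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Klein-Gordon-Zakharov without radial symmetry]{Scattering below the ground state for the 3D Klein-Gordon-Zakharov system without radial symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We remove the radial assumption from the scattering theorem below the ground state for the 3D Klein-Gordon-Zakharov system when the sound speed $\al$ is large, and we show that it cannot be removed when $\al$ is near $1$. For every $\al>1$, all small solutions in the energy space scatter.
\end{abstract}

\maketitle

\section{Introduction}
In this paper we study general finite energy solutions of the Klein-Gordon-Zakharov system
\EQ{\label{KGZ}
 \begin{cases}\ddot u-\Delta u+u=nu,\\ \ddot n/\al^2-\Delta n=-\Delta u^2,\end{cases}}
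for real functions $u,n$ on $\R^{1+3}$ and a sound speed $\al>0$. The data
\[
 (u,\dot u,n,\dot n)(0)=(u_0,u_1,n_0,n_1)\in\cH:=H^1\times L^2\times L^2\times\dot H^{-1}
\]
are not assumed to have any symmetry. With $D=\sqrt{-\Delta}$, the energy is
\[
 E=\int_{\R^3}\frac{u^2+|\na u|^2+\dot u^2}2+\frac{|D^{-1}\dot n|^2/\al^2+n^2}4-\frac{nu^2}2\,dx.
\]
A solution \emph{scatters} if it is asymptotic in $\cH$ to a solution of the linear equations.

The system couples Langmuir and ion sound waves. For its local theory see Ozawa, Tsutaya and Tsutsumi \cite{OTT2} and Pecher \cite{P}. Small solutions are known to scatter for regular localized data \cite{OTT1,CX}, for radial data in $\cH$ when $\al\ne1$ \cite{GNW1}, and in dimensions five and higher \cite{KK}. For large solutions, let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$, so that $(\pm Q,Q^2)$ are static solutions of \eqref{KGZ}, and put
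\begin{gather*}
 J(\fy)=\tfrac12\|\fy\|_{H^1}^2-\tfrac14\|\fy\|_4^4,\\
 K_0(\fy)=\|\fy\|_{H^1}^2-\|\fy\|_4^4,\qquad K_2(\fy)=\|\na\fy\|_2^2-\tfrac34\|\fy\|_4^4.
\end{gather*}
Guo, Nakanishi and Wang \cite{GNW2} proved that, for $\al\ne1$, a radial solution with $E<J(Q)$ scatters if $K_i(u_0)\ge0$ and blows up in finite time if $K_i(u_0)<0$. They noted that the blow-up part needs no symmetry. Their scattering part depends on radial Strichartz estimates, and we know of no non-radial scattering result in $\cH$, even for small data. For the 3D Zakharov system the radial theory now goes slightly above the ground state \cite{GN}, but the non-radial small data problem is recorded as open in \cite{GN,CN}. The non-radial 4D Zakharov system below the ground state is treated in \cite{CN}.

Our goal is to decide whether the theorem of \cite{GNW2} survives without symmetry. The answer depends on $\al$. In the following statements, uniqueness refers to the class defined in Section \ref{sec:approx}.

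\begin{thm}\label{thm:large}
There is $\al_0>1$ such that the following holds for all $\al\ge\al_0$ and all data in $\cH$.

(a) If $E<J(Q)$ and $K_i(u_0)\ge0$ for $i=0$ or $i=2$, then \eqref{KGZ} has a unique global solution, and it scatters in both time directions.

(b) If $E=J(Q)$ and $K_0(u_0)\ge0$, then \eqref{KGZ} has a unique global solution. In each time direction it either scatters or converges in $\cH$ to a translate of one of the static solutions $(\pm Q,Q^2)$.
\end{thm}

\begin{thm}\label{thm:small}
For each $\al_1>1$ there is $\e_1>0$ such that, for all $\al\ge\al_1$ and all data of norm at most $\e_1$ in $\cH$, the system \eqref{KGZ} has a unique global solution, and it scatters in both time directions.
\end{thm}

\begin{thm}\label{thm:tw}
There are absolute constants $\e_0,C>0$ with the following property. If $0<\e\le\e_0$ and $|\al^2-1|\le\e^2/2$, then \eqref{KGZ} has a traveling wave solution in $\cH$ with
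\[
 0<E\le C\e<J(Q),\qquad K_0(u)>0,\qquad K_2(u)>0.
\]
\end{thm}

\begin{rem}
Theorem \ref{thm:large}(a) and the blow-up result of \cite{GNW2} give the full dichotomy below $J(Q)$ for $\al\ge\al_0$. Traveling waves do not scatter, so the same statement is false for $\al$ near $1$, on both sides. There the non-radial scattering threshold is $O(|\al-1|^{1/2})$. Moreover, Theorem \ref{thm:small} is false for $\al=1$.
\end{rem}

\begin{rem}
We obtain no numerical value for $\al_0$, and we do not determine the threshold for $1<\al<\al_0$. We prove no scattering result for $\al<1$, where waves of arbitrarily low frequency are resonant.
\end{rem}

The main step is a global estimate of the quadratic interactions, Proposition \ref{prop:main}. It rests on a trilinear restriction estimate with exponent below $1$. For fixed compact hypersurfaces such an estimate is due to Bejenaru \cite{B}, who obtained the sharp range up to the endpoint. Bejenaru, Borges and Chan \cite{BBC} have recently developed a transference theory for trilinear restriction and applied it to a quadratic Schr\"odinger equation in 3D. Trilinear transversality was used earlier in the local theory of Zakharov type systems \cite{BH,P}.

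For \eqref{KGZ} there are two further difficulties. Transversality fails at collinear resonances, and all angular scales around them contribute equally. Also, the two Klein-Gordon waves in a resonance can have the same velocity. We sum the angular scales by concentration estimates, and we treat the second problem by estimating two Duhamel iterations together. The resulting bound is $O(\al^{-1/4})$. This makes \eqref{KGZ} a global perturbation of the cubic Klein-Gordon equation, for which we use \cite{IMN,NS}. A monotonicity formula then takes us all the way to the energy $J(Q)$.

\section{Hamiltonian and variational structures}

\subsection{A virial type identity}
Put
\[
 \cU=\LR Du-i\dot u,\qquad m=n-u^2,\qquad \cM=m-i(\al D)^{-1}\dot n.
\]
Then \eqref{KGZ} and its energy become
\begin{gather}
 (\partial_t-i\LR D)\cU=-i(u^3+mu),\qquad(\partial_t-i\al D)\cM=-2u\dot u,\label{sys}\\
 E=J(u)+\tfrac12\|\dot u\|_2^2+\tfrac14\|\cM\|_2^2.\label{en}
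\end{gather}
Let $Y(t)=\LR{u,\dot u}+\al^{-2}\LR{D^{-1}\dot n,D^{-1}u^2}$. Since $L^{6/5}\subset\dot H^{-1}$, this quantity is bounded on bounded subsets of $\cH$. For a solution continuous in $\cH$ we have $D^{-1}u^2\in C_tH^1\cap C^1_tL^2$ and $\ddot n=-\al^2D^2m$. The terms $\LR{m,u^2}$ therefore cancel in $Y'$, and
\EQ{\label{vir}
 Y'=-K_0(u)+\|\dot u\|_2^2+2\al^{-2}\LR{D^{-1}\dot n,D^{-1}(u\dot u)}.}

\subsection{Variational estimates}
The characterization of $Q$ (see \cite[Chapter 2]{NSb}) is equivalent to the sharp Sobolev inequality
\EQ{\label{sob}4J(Q)\|\fy\|_4^4\le\|\fy\|_{H^1}^4.}
Equality holds only for multiples of translates of $Q$, and $\|Q\|_{H^1}^2=\|Q\|_4^4=4J(Q)$. When $J(\fy)<J(Q)$, the conditions $K_0(\fy)\ge0$ and $K_2(\fy)\ge0$ are equivalent \cite{IMN}. So all data in Theorem \ref{thm:large} belong to
\[
 \K:=\{(u,\dot u,n,\dot n)\in\cH: E\le J(Q),\ K_0(u)\ge0\}.
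\]

\begin{lem}\label{lem:var}
In $\K$ we have
\begin{gather}
 \|u\|_{H^1}^2+2\|\dot u\|_2^2+\|\cM\|_2^2\le4J(Q),\label{bd}\\
 J(Q)-E+\tfrac12\|\dot u\|_2^2+\tfrac14\|\cM\|_2^2=J(Q)-J(u)\le\frac{K_0(u)^2}{4\|u\|_4^4}\quad(u\ne0).\label{gap}
\end{gather}
A continuous curve of constant energy can leave $\K$ only through a translate of $(\pm Q,0,Q^2,0)$.
\end{lem}
\begin{proof}
The left side of \eqref{bd} equals $4E-K_0(u)$. The inequality in \eqref{gap} is \eqref{sob}, because $J(u)+K_0(u)^2/(4\|u\|_4^4)=\|u\|_{H^1}^4/(4\|u\|_4^4)$. Since $K_0\ge0$ near the origin, an exit point has $K_0(u)=0$ and $u\ne0$. Then \eqref{gap} gives $\dot u=0$, $\cM=0$ and equality in \eqref{sob}.
\end{proof}

\section{Traveling waves below the ground state}
Here we prove Theorem \ref{thm:tw}. Let $\e\le1/2$ and put
\[
 v=\sqrt{1-\e^2},\qquad\beta=\e^{-2}(1-v^2/\al^2)\in[1/3,2],\qquad y=\Big(\frac{x_1-vt}\e,x_2,x_3\Big).
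\]
The pair $u=\e\Phi(y)$, $n=\Psi(y)$ solves \eqref{KGZ} provided that
\EQ{\label{ell}
 -\Delta\Phi+\Phi=\Psi\Phi,\qquad\Psi=a(-i\na)\Phi^2,\qquad a(\eta)=\frac{\eta_1^2+\e^2|\eta'|^2}{\beta\eta_1^2+|\eta'|^2},}
where $\eta'=(\eta_2,\eta_3)$. This has the form of the stationary Davey-Stewartson equation (cf.\ \cite{Ci}), and we solve it by concentration-compactness. Let
\[
 B(\fy)=\LR{a(-i\na)\fy^2,\fy^2},\qquad B_*=\sup\{B(\fy):\|\fy\|_{H^1}=1\}.
\]
Since $\eta_1^2/(2|\eta|^2)\le a\le3$, we have $B_*\sim1$ uniformly in $\e$ and $\al$.

A maximizing sequence does not tend to zero in $L^4$. After translations, a subsequence is therefore of the form $\fy+r_k$ with $\fy\ne0$ and $r_k\rightharpoonup0$ in $H^1$. In $L^2$ we have $\fy r_k\to0$ and $r_k^2\rightharpoonup0$. Hence
\[
 B_*=B(\fy)+\lim B(r_k)\le B_*\big(\|\fy\|_{H^1}^4+(1-\|\fy\|_{H^1}^2)^2\big).
\]
This forces $\|\fy\|_{H^1}=1$, so $\fy$ is a maximizer. Then $\Phi=B_*^{-1/2}\fy$ solves \eqref{ell}, with $\|\Phi\|_{H^1}+\|\Psi\|_2\lec1$.

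In the original variables $\|u\|_{H^1}^2+\|n\|_2^2\lec\e$. As $\partial_t=-v\partial_{x_1}$, the same bound holds for $\|\dot u\|_2^2+\|D^{-1}\dot n\|_2^2$. Thus $E\lec\e$. For small $\e$, the inequality $\|u\|_4^4\lec\|u\|_2\|\na u\|_2^3$ shows that $K_0(u)$, $K_2(u)$ and $E$ are positive. \qed

\section{A trilinear restriction estimate}\label{sec:tri}
We need a version of the estimate of \cite{B} that is uniform over possibly unbounded pieces of quadrics. Any exponent below $1$ suffices, which allows a short proof. It combines the multilinear restriction estimate \cite{BCT}, proved by the iteration of \cite{G}, with a broad-narrow alternative as in \cite{BG} and a variant of the $\e$-removal in \cite{T}. As in \cite{B}, the gain comes from localization near a submanifold.

Let $p_1,p_2,p_3$ be real quadratic polynomials on $\R^4$ with
\EQ{\label{quad}|\na^2p_j|\le A,\qquad(\na^2p_j)e_4=-e_4.}
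Let $S_j(\de)=\{\eta:p_j(\eta)=0,\ |\na p_j(\eta)-e_j|\le\de\}$, and let $\sigma_j$ be surface measure divided by $|\na p_j|$. For $\ell^2$-valued $g_j\in L^2(S_j(\de),\sigma_j)$ put
\[
 u_j(y)=\int e^{iy\cdot\eta}g_j(\eta)\,d\sigma_j(\eta).
\]
Fix an even function $\psi\sim\LR y^{-10}$ with $\hat\psi$ supported in the open unit ball, and define
\[
 G_ru=|u|^2*r^{-4}\psi(\cdot/r),\qquad\cG_r=(G_ru_1\cdot G_ru_2\cdot G_ru_3)^{1/2}.
\]
Note that $G_ru(y)\lec\LR{(y-y')/r}^{10}G_ru(y')$.

\begin{prop}\label{prop:tri}
There are $s\in(0,1)$ and $\de=\de(A)>0$ such that
\[
 \sum_{z\in\Z^4}\cG_1(z)^s\lec_A\prod_{j=1}^3\|g_j\|_2^s.
\]
\end{prop}

\begin{proof}
Normalize $\|g_j\|_2=1$. In Steps 1 and 2 we allow $g_j$ to live on $S_j(2\de)$. Any two points of this set satisfy
\EQ{\label{mid}\tfrac12(\na p_j(\eta)+\na p_j(\eta'))\cdot(\eta-\eta')=0,}
so $|\eta_j-\eta_j'|\le2\de|\eta-\eta'|$. In particular $S_j(2\de)$ is a graph over $e_j^\perp$, and Plancherel's theorem on the hyperplanes $y_j=\text{const}$ gives
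\EQ{\label{mass}G_Ru_j\lec R^{-3}.}
We take $1/\de$ to be an integer, and the scales $r,L,R\ge1$ to be powers of it. Constants written $C_A$ do not depend on $\de$.

{\bf Step 1:} Change of scale.

Call $v$ \emph{flat in $y_i$} at scale $r$ if $|\eta_i-\eta_i'|\le C_A\de/r$ for all $\eta,\eta'\in\operatorname{supp}\hat v$ with $|\eta-\eta'|\le1/r$. Then $G_rv$ has Fourier support in $|\eta_i|\le C_A\de/r$. So it is reproduced by convolution, in the flat variables, with a Schwartz function at scale $r/\de$. Consequently, on a cube $B$ with side $r/\de$ and center $z$, the function $G_rv$ has a majorant which is independent of the flat variables and has mean at most $C_AG_{r/\de}v(z)$.

If each $v_i$ is flat in $y_i$, the Loomis-Whitney inequality in $\R^4$ now gives
\EQ{\label{LW4}\int_B\prod_{i=1}^4(G_rv_i)^{1/3}\le C_A\int_B\prod_{i=1}^4(G_{r/\de}v_i)^{1/3}.}
If in addition one of $v_1,v_2,v_3$ is flat in $y_4$, then Cauchy-Schwarz in $y_4$ and Loomis-Whitney in $\R^3$ give
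\EQ{\label{LW3}\int_B\prod_{i=1}^3(G_rv_i)^{1/2}\le C_A\int_B\prod_{i=1}^3(G_{r/\de}v_i)^{1/2}.}
Without this additional flatness, \eqref{LW3} holds with an extra factor $\de^{-1/2}$. Indeed, $G_rv_1$ varies slowly at scale $r$, so taking the supremum in $y_4$ multiplies the mean of its majorant by $O(\de^{-1})$.

Put $\e=\log C_A/\log(1/\de)$, which is as small as we please. Iterating the last inequality and using \eqref{mass}, we obtain for any cube $B_R$ of side $R$
\EQ{\label{L1}\int_{B_R}\cG_L\lec R^\e(R/L)^{1/2}R^4R^{-9/2}=R^\e L^{-1/2}\qquad(1\le L\le R).}

{\bf Step 2:} Local estimate.

We claim that there is an absolute $s_0\in(8/9,1)$ such that
\EQ{\label{loc}|\{y\in B_R:\cG_1(y)>\mu\}|\lec R^{2\e}\mu^{-s_0}.}
Let $L\le R$ be large in terms of $\de$. Partition $\R^4$ into cubes $\tau$ of side $L^{-2}$, and let $u_{j,\tau}$ be the part of $u_j$ on which $\na p_j\in\tau$. There are $O(L^8)$ such parts.

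Divide $B_R$ into cubes $B$ of side $L$. For each $B$ choose $\tau_j$ maximizing $G_1u_{j,\tau}$ at the center of $B$. Then $G_1u_j\lec L^CG_1u_{j,\tau_j}$ on $B$; here and below the exponents of $L$ are absolute. Let $a_j$ be the center of $\tau_j$, and let $\nu=e_4+O(\de)$ be the unit normal to $a_1,a_2,a_3$. Take $\chi\in C_0^\I(-2,2)$ equal to $1$ on $[-1,1]$, and define $u_j^\nu$ by multiplying $g_j$ by $\chi(L\nu\cdot\na p_j)$.

The function $\nu\cdot\na p_j$ is affine, with gradient $-e_4+O(A\de)$. Hence $u_j^\nu$ is flat in $y_4$ at all scales $r\le\de L$. It is also an average of translates of $u_j$ against a Schwartz weight at scale $L$, so $G_Lu_j^\nu\lec G_Lu_j$.

For $y\in B$ choose $j$ maximizing $G_1u_j(y)$. Call $y$ \emph{narrow} if $G_1u_j(y)\le4G_1u_j^\nu(y)$, and \emph{broad} otherwise. Iterating \eqref{LW3} in each $B$ and then using \eqref{L1}, we get
\EQ{\label{nar}\int_{\rm narrow}\cG_1\lec L^\e\int_{B_R}\cG_L\lec R^{2\e}L^{-1/2}.}

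At a broad point, $G_1u_j\lec L^CG_1v_4$ for one of the parts $v_4=(u_j-u_j^\nu)_\tau$. The center $a_4$ of this $\tau$ satisfies $|\nu\cdot a_4|\ge1/(2L)$. With $v_i=u_{i,\tau_i}$ for $i\le3$, the choice of $j$ gives
\[
 \cG_1^{8/9}\lec L^C\prod_{i=1}^4(G_1v_i)^{1/3}.
\]
Only $O(L^C)$ quadruples $(v_i)$ occur. For each of them we change the frequency variables to $(a_i\cdot\eta)_{i\le4}$. This map is bounded and its inverse has norm $O(L)$. By \eqref{mid}, $|a_i\cdot(\eta-\eta')|\lec L^{-2}|\eta-\eta'|$ on the Fourier support of $v_i$, so $v_i$ becomes flat in the $i$-th variable at all scales. The change of variables alters the weights, the size of $B_R$ and the bound \eqref{mass} only by powers of $L$. Iteration of \eqref{LW4} thus yields
\EQ{\label{bro}\int_{\rm broad}\cG_1^{8/9}\lec R^\e L^{C_1}}
with an absolute $C_1\ge1$.

Take $L\sim\mu^{-1/(18C_1)}$. Then \eqref{nar} and \eqref{bro} give \eqref{loc} with $s_0=1-1/(36C_1)$. If this $L$ exceeds $R$, we use $|B_R|\le L^4$ instead. If it is not large, we use \eqref{L1} with $L=1$.

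{\bf Step 3:} Removal of the loss.

Fix $j$. Multiply $\sigma_j$ by a smooth cutoff in $\na p_j$ which equals $1$ on $S_j(\de)$ and vanishes outside $S_j(2\de)$. In the resulting $L^2$ space we have $G_1u_j(z)=\LR{H_zg_j,g_j}$, where $H_z\ge0$ has the kernel $e^{iz\cdot(\eta'-\eta)}\hat\psi(\eta-\eta')$. We claim that
\EQ{\label{orth}\|H_zH_{z'}\|\lec\LR{z-z'}^{-1/2}.}
The kernel of $H_zH_{z'}$ is supported in $|\eta-\eta'|\le2$. It is an oscillatory integral with phase $(z-z')\cdot\eta''$ over a part of the graph of bounded diameter. If $|z_j-z_j'|\le|z-z'|/2$, the phase is nonstationary. Otherwise its second derivative in $\eta_4''$ has size $|z-z'|$ by \eqref{quad}. Van der Corput's lemma and Schur's test give \eqref{orth}.

Let $\mu$ be small and let $X\subset\Z^4$ be a set of at most $1/\mu$ points at which $\cG_1>\mu$. By \eqref{mass}, $G_1u_j\ge c\mu^2$ on $X$. Split $X$ into clusters $X_k$ of diameter at most $\mu^{-21}$ and mutual distance at least $\mu^{-20}$. Let $P_{j,k}$ be the spectral projection of $\sum_{z\in X_k}H_z$ to $[c\mu^2/4,\I)$. Replacing $g_j$ by $P_{j,k}g_j$ reduces $G_1u_j$ on $X_k$ by at most a factor $4$.

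For $k\ne k'$, \eqref{orth} gives $\|P_{j,k}P_{j,k'}\|\lec\mu^{-4}\mu^{-2}\mu^{10}$. Hence $\sum_k\|P_{j,k}g_j\|_2^2\lec1$. We apply \eqref{loc} to each cluster and use $3s_0\ge2$ to find
\[
 \#X\lec\mu^{-s_0-42\e}\sum_k\prod_j\|P_{j,k}g_j\|_2^{s_0}\lec\mu^{-s_0-42\e}.
\]
Choose $\de$ so that $s_0+42\e<s:=(1+s_0)/2$. For small $\mu$ the right side is less than $\lfloor1/\mu\rfloor$, so it bounds the number of all lattice points with $\cG_1>\mu$. Since $\cG_1\lec1$, the proposition follows.
\end{proof}

\section{Nonlinear estimates}
In this section $\al\ge\al_1>1$. Constants may depend on $\al_1$ but not on $\al$.

\subsection{Function spaces and the main estimate}
Let $h$ be one of the symbols $\pm\LR\xi$, $\al|\xi|$. A \emph{step wave} is a finite sum $\sum_I1_I(t)e^{ith(D)}f_I$ over disjoint bounded intervals $I=[a,b)$. It is a $U^p$ \emph{atom} if $\sum\|f_I\|_2^p\le1$, and $U^p$ is the associated atomic space. The $V^2$ norm of a right continuous function $u$ is the sum of the supremum and the $2$-variation of $e^{-ith(D)}u(t)$ in $L^2$. We write $V^2_\pm$ and $V^2_w$ for the three symbols. Functions on a bounded interval are extended by zero.

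We use the following facts from \cite{HHK}. For $p>2$ and $u$ compactly supported in time, $\|u\|_{U^p}\lec\|u\|_{V^2}$. The $V^2$ norm of the Duhamel integral of $F$ is controlled by the space-time pairings of $F$ with $U^2$ atoms. Finally, let $\Pi_\le$ be a smooth cutoff to $|\tau-h(\xi)|\le\mu$ and $\Pi_>=1-\Pi_\le$. Then $\|\Pi_>u\|_{L^2_{t,x}}\lec\mu^{-1/2}\|u\|_{V^2}$. The operator $\Pi_\le$ averages time translates of $e^{-ith(D)}u$, so estimates in terms of $\|u\|_{U^p}$ also hold for $\Pi_\le u$.

The exponent $p>2$ will be close to $2$. The usual Strichartz estimates then hold in $U^p$. For a Klein-Gordon wave $u$ with $\LR\xi\sim N$ and a sound wave $W$ with $|\xi|\sim\la$, both of norm one, they read
\EQ{\label{str}
 &\|u\|_{L^3_tL^6_x}\lec N^{2/3},\qquad\|u\|_{L^6_tL^3_x}\lec N^{1/3},\qquad\|u\|_{L^4_tL^3_x}\lec N^{5/12},\\
 &\|W\|_{L^3_tL^6_x}\lec\la^{2/3},\qquad\|W\|_{L^6_tL^3_x}\lec\la^{1/3}.}
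Let $\cI_wF=\int_{-\I}^te^{i(t-t')\al D}F(t')dt'$, and let $P_\la$, $\la\in2^\Z$, be Littlewood-Paley multipliers with $\sum P_\la^2=1$.

\begin{prop}\label{prop:main}
Let $\cU_1,\dots,\cU_4$ have norm at most one in $V^2_\pm$ on a bounded interval, with arbitrary signs. Put $F=(\LR D^{-1}\cU_1)\cU_2$ and $F'=(\LR D^{-1}\cU_3)\cU_4$. Then, uniformly in the interval,
\[
 \|\cI_wF\|_{V^2_w}\lec\al^{-1/4},\qquad|\LR{\cI_wF',F}_{t,x}|\lec\al^{-1/2}.
\]
The pairings of $F$ with $\cI_wF'$ and with free $L^2$ waves are given by absolutely convergent Littlewood-Paley expansions.
\end{prop}

We first reduce this to dyadic pieces. Let $u_j\in V^2_\pm$ have norm at most one and frequency $\LR\xi\sim N_j$, where $N_1\le N_2=:N$. We will construct a decomposition $P_\la(u_1u_2)=A_\la+B_\la$ in which
\EQ{\label{typeA}|\LR{W,A_\la}_{t,x}|\le\e_\la\|W\|_{V^2_w},\qquad\|\e_\la\|_{\ell^2_\la}\lec\al^{-1/4}N_1N^{-1/8}.}
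The term $B_\la$ will vanish unless $N_1\sim N\sim\al\la$, and any two such terms will satisfy
\EQ{\label{typeB}\|\cI_wB_\la\|_{V^2_w}^2+|\LR{\cI_wB'_\la,B_\la}_{t,x}|\lec\al^{1/2}\la.}
Since $\al^{1/4}\la^{1/2}\sim\al^{-1/4}N^{1/2}$ in this range, we may include this quantity in $\e_\la$. Then the retarded and the advanced Duhamel integrals of $A_\la$ and $B_\la$ are $O(\e_\la)$ in $V^2_w$; the two differ, up to sign, by a free wave. So all four pairings of $\cI_wA'_\la,\cI_wB'_\la$ with $A_\la,B_\la$ are $O(\e_\la\e_\la')$. The operator $\LR D^{-1}$ supplies at least a factor $N_1^{-1}$, and summation proves Proposition \ref{prop:main}. It remains to establish \eqref{typeA} and \eqref{typeB}.

\subsection{Nonresonant terms}
The phase of the interaction is
\[
 \Omega=\pm\LR{\xi_1}\pm\LR{\xi_2}-\al|\xi_3|,\qquad\xi_3=\xi_1+\xi_2,\quad|\xi_3|\sim\la\lec N.
\]
We take the modulation threshold $\mu$ to be a small constant times $\al\la$, and put $\|u\|_*=\|u\|_{U^p}+\mu^{1/2}\|\Pi_>u\|_{L^2_{t,x}}$.

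\begin{lem}\label{lem:nr}
The numbers $d_\la=\la^{-1/2}\|P_\la(u_1u_2)\|_{L^2_{t,x}}$ satisfy
\[
 \|d_\la\|_{\ell^2}\lec N_1N^{-1/6}\|u_1\|_{U^p}\|u_2\|_{U^p}.
\]
If $|\Omega|>3\mu$ for all frequencies contributing to $P_\la(u_1u_2)$, then
\[
 |\LR{W,P_\la(u_1u_2)}_{t,x}|\lec\al^{-1/2}\big(d_\la+\min(1,\la)^{1/6}N_1N^{-1/6}\|u_1\|_*\|u_2\|_*\big)\|W\|_{V^2_w}.
\]
\end{lem}
\begin{proof}
If $N_1\sim N$, the first bound follows from $L^{3/2}\subset\dot H^{-1/2}$ and the $L^4L^3$ estimate. If $N_1\ll N$, then $\la\sim N$ and we use $L^3L^6\times L^6L^3$.

For the second bound, split $W=\Pi_>W+\Pi_\le W$. The first part contributes $\al^{-1/2}d_\la$. Put $W_\la=P_\la\Pi_\le W$. In the remaining part, one of $u_1,u_2$ has high modulation. If it is $u_2$, we estimate $\|W_\la u_1\|_{L^2_{t,x}}$ by \eqref{str}, which gives the factor $\min(\la^{2/3}N_1^{1/3},\la^{1/3}N_1^{2/3})$. This suffices. The case of $u_1$ is the same when $N_1\sim N$.

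When $N_1\ll N\sim\la$, we need
\[
 \|P_{\lec N_1}(\overline{W_\la}u_2)\|_{L^2_{t,x}}\lec N_1N^{1/3}\|W\|_{U^p}\|u_2\|_{U^p}.
\]
For free waves, localize both factors to frequency cubes of side $N_1$. The group velocities then differ by $\gtrsim\al-1$ in a fixed direction, so Plancherel and Cauchy-Schwarz give the constant $N_1$. This bound extends to $U^2\times U^2$. The $L^4_{t,x}$ estimates give the constant $N$ on $U^4\times U^4$. Split each $U^p$ atom according to whether $\|f_I\|_2\ge N^{-3}$. The first part is $O(N^{3(p-2)/2})$ in $U^2$ and the second is $O(N^{-1})$ in $U^4$. This proves the estimate for $p\le2.1$.
\end{proof}

Since $|\LR{\xi_1}-\LR{\xi_2}|\le|\xi_3|$ and $\al\ge\al_1$, we have $|\Omega|\gtrsim\al\la$ unless
\EQ{\label{range}\text{both signs are $+$}\quad\text{and}\quad N_1\sim N\sim\al\la.}
So outside this range we take $B_\la=0$, and Lemma \ref{lem:nr} gives \eqref{typeA}.

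Assume \eqref{range} from now on. Decompose $u_1,u_2$ into frequency cubes $\cC_1,\cC_2$ of side $\de\la$, where $\de$ is a small constant. There are $O(\al^3)$ cubes, and each interacts with $O(1)$ others. Call a pair \emph{resonant} if $|\Omega|\le\de\al\la$ somewhere on it. The pieces satisfy $\sum_\cC\|u_{j,\cC}\|_*^p\lec1$. Hence summing Lemma \ref{lem:nr} over the nonresonant pairs loses only $\al^{3(1-2/p)}\le\al^{1/4}$, and we put these pairs into $A_\la$.

\subsection{Geometry of the resonant terms}
Fix a resonant pair and put $\cC_3=\cC_1+\cC_2$. Let $c_0$ be a small constant, chosen before $\de$. We distinguish two cases.

\emph{Case I:} neither cube meets $\{|\xi|\le c_0\la\}$. Then $|\xi_1|\sim|\xi_2|\sim\rho$ for a dyadic $\rho$ with $\la\lec\rho\lec N$. We call the indices $1,2$ \emph{long}.

\emph{Case II:} one cube, which by symmetry we take to be $\cC_2$, meets this ball. Then $|\xi_1|\sim|\xi_3|\sim\rho:=\la$. We call the indices $1,3$ \emph{long}.

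As in \cite{TVV}, we apply a Whitney decomposition to the directions $\om,\om'$ of the two long frequencies. Up to a null set, $S^2\times S^2$ is a disjoint union of products $\ka\times\ka'$ of dyadic caps of diameter $\sim\de\te$, on which $|\om\wedge\om'|\sim\te$. Here $\te$ is dyadic, and each cap occurs $O(1)$ times.

Fix a product which contributes. Choose $\xi_j^0\in\cC_j$ with $\xi_3^0=\xi_1^0+\xi_2^0$ and with the long directions in $\ka\times\ka'$. Put
\[
 \om=\xi_1^0/|\xi_1^0|,\qquad b=\rho\te.
\]
Then $|\xi_1^0\wedge\xi_3^0|\sim\rho b$, so $b\lec\la$, and each $\xi_j^0$ lies within $O(b)$ of the line $\R\om$. The interacting frequencies lie in the tubes
\[
 \cT_j=\{\xi_j^0+r\om+\xi:|r|\le C\de\la,\ |\xi|\le C\de b\}.
\]

Let $(c_1,c_2,c_3)=(1,1,\al)$, $h_1=h_2=\LR\xi$, $h_3=\al|\xi|$ and $\tau_j=h_j(\xi_j^0)$. Let $e$ be a unit normal to the plane of the $\xi_j^0$. For $(Z_0,Z)\in\R^{1+3}$ define
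\[
 \cL(Z_0,Z)=\Big(b^{-2}\big(c_j^{-2}\tau_jZ_0-\xi_j^0\cdot Z\big)_{j=1,2,3},\ b^{-1}e\cdot Z\Big).
\]
The sum of the first two components minus the third is $b^{-2}(\tau_1+\tau_2-\al^{-2}\tau_3)Z_0$. By resonance, $\tau_1+\tau_2-\al^{-2}\tau_3=(1-\al^{-2})\tau_3+O(\de N)\sim N$. This determines $Z_0$, and then the two long components determine the part of $Z$ orthogonal to $e$. We obtain
\EQ{\label{norm}|\cL(Z_0,Z)|\sim\frac N{b^2}|Z_0|+\frac\rho{b^2}|\om\cdot Z|+\frac1b|Z|,\qquad|\det\cL|\sim\frac{N\rho}{b^6}.}

Regard
\[
 p_1=p_2=\frac{\tau^2-|\xi|^2-1}{2b^2},\qquad p_3=\frac{\al^{-2}\tau^2-|\xi|^2}{2b^2}
\]
as polynomials in $\eta=\cL(\tau,\xi)$, and let $S_j$ be the image under $\cL$ of the graph of $h_j$ over $\cT_j$. By construction $\na p_j=e_j$ at $\cL(\tau_j,\xi_j^0)$. By \eqref{norm}, the condition \eqref{quad} holds with $A$ independent of $\de$, and $|\na p_j-e_j|\lec\de$ on $S_j$. We fix $\de$ so small that Proposition \ref{prop:tri} applies.

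On $S_j$ we have $d\sigma_j\sim c_j^2\rho b^{-4}d\xi$. So we put
\[
 \tilde u_j(y)=c_j\rho^{1/2}b^{-2}u_j(\cL^Ty).
\]
If $u_j=e^{ith_j(D)}f$ has frequencies in $\cT_j$, then $\tilde u_j$ is of the form considered in Section \ref{sec:tri}, with $\|g_j\|_2\sim\|f\|_2$. For any three functions, with $q_z=z+[0,1)^4$,
\EQ{\label{Tz}
 \int|u_1u_2u_3|\,dtdx\sim\la^{1/2}\sum_{z\in\Z^4}T_z,\qquad T_z:=\Big(\frac\la\rho\Big)^{1/2}\int_{q_z}|\tilde u_1\tilde u_2\tilde u_3|\,dy.}
Note also that $t$ varies by $O(N/b^2)$ on each $q_z$.

\begin{lem}\label{lem:bil}
Let $\{i,k\}$ be $\{1,3\}$ or $\{2,3\}$, or $\{1,2\}$ in Case II. For $\ell^2$-valued free waves with frequencies in $\cT_i$ and $\cT_k$,
\[
 \int_{q_z}|\tilde u_i|^2|\tilde u_k|^2\lec\frac\rho\la\,G_1\tilde u_i(z)\,G_1\tilde u_k(z).
\]
\end{lem}
\begin{proof}
It suffices to treat scalar waves. Multiply both by a Schwartz function adapted to $q_z$ with compact Fourier support. By Plancherel and Cauchy-Schwarz, it is enough to show for each $\eta$ that the points of $S_i$ within $O(1)$ of $\eta-S_k$ lie in $O(\rho/\la)$ unit balls.

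We choose $i$ long, and $i\ne3$ if possible. Let $\om_i=\xi_i^0/|\xi_i^0|$. By \eqref{norm}, a point of $S_i$ with $|\xi|=r$ equals $\cL(h_i(r),r\om_i)+O(1)$. Take two of the points in question, with radii $r,r'$, and let $v=(h_i(r)-h_i(r'))/(r-r')$. Applying \eqref{mid} to the two corresponding points of $S_k$, whose midpoint we denote by $\cL(\tau_*,\xi_*)$, we get
\[
 |r-r'|\,\Lambda\lec b^2,\qquad\Lambda:=|c_k^{-2}\tau_*v-\xi_*\cdot\om_i|.
\]
If $k=3$, then $\Lambda\ge(1-\al^{-1})|\xi_3^0|-O(b+\de\la)$. So $|r-r'|\lec b^2/\la$ when $b\ll\la$, and this bound is trivial when $b\sim\la$. If $(i,k)=(1,2)$ in Case II, then $\tau_*v\sim\la$ and $|\xi_*|\le2c_0\la$, so again $|r-r'|\lec b^2/\la$. In both situations a radial interval of length $b^2/\rho$ gives a set of diameter $O(1)$, which proves the claim. Finally, if $(i,k)=(3,2)$ in Case II, then $v=\al$ and $\Lambda\gtrsim\al N$. By \eqref{norm} the two points are within $O(1)$ of each other.
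\end{proof}

A step wave is \emph{of type $\ell$} if it has at most $\ell$ steps, each of norm at most $\ell^{-1/2}$. It has \emph{density $\ga$} if, for each step, the directions in the Fourier support form a set of measure at most $\ga\te^2$. We use the same word for the components of an $\ell^2$-valued wave.

\begin{lem}\label{lem:gain}
Let $u_j$ be a step wave of type $\ell_j$ with frequencies in $\cT_j$. When $j$ is long or $j=3$, suppose that it has density $\ga_j$. Then
\[
 \sum_zT_z^s\lec1,\qquad\sup_zT_z\lec\min\big(\ell_1^{-1/2},\ \ell_2^{-1/2},\ \min_j\ga_j^{1/2}\big).
\]
The same holds if $u_3$ is an $\ell^2$-valued free wave of norm one. For a step wave $u_3$ we also have $\sup T_z\lec\al^2\ell_3^{-1/2}$, provided that we are in Case II or that all its steps have length $\gtrsim N/(\al b)^2$.
\end{lem}
\begin{proof}
A step wave $u_j$ is dominated by the $\ell^2$-valued free wave $\mathbf u_j=(e^{ith_j(D)}f_I)_I$, of norm at most one. Lemma \ref{lem:bil} and Cauchy-Schwarz give
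\[
 T_z\lec\prod_j(G_1\tilde{\mathbf u}_j(z))^{1/2}.
\]
Proposition \ref{prop:tri} yields the first bound.

By Schur's test, $G_1\tilde{\mathbf u}_j$ is controlled by the largest $\sigma_j$-measure of the part of a Fourier support in a unit ball. On a unit ball $\tau$ varies by $O(b^2/N)$. So $|\xi|$ varies by $O(b^2/\rho)$ for a long Klein-Gordon wave, and by $O(b^2/(\al N))$ for $j=3$. In both cases the measure is $O(\ga_j)$.

The time extent of $q_z$ gives $\|\tilde u_j\|_{L^2(q_z)}\lec c_j\ell_j^{-1/2}$. Applying Lemma \ref{lem:bil} to the other two factors, we get $T_z\lec c_j\ell_j^{-1/2}$ for $j=1,2$, and for $j=3$ in Case II. Under the assumption on the lengths, $q_z$ meets $O(\al^2)$ steps of $u_3$, and each contributes $O(\ell_3^{-1/2})$.
\end{proof}

We will use this lemma through $\sum T_z\lec(\sup T_z)^{1-s}$. To sum over the caps, we use an angular version of the norms of Moyua, Vargas and Vega \cite{MVV}. Let $q=p/(p-1)<2$ and $\Phi_f(\om')^2=\int_0^\I|\hat f(r\om')|^2r^2dr$. For a function $f$ and a step wave $u$ put
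\[
 [f]_\ka=|\ka|^{1/2-1/q}\|\Phi_f\|_{L^q(\ka)},\qquad[u]_\ka=\Big(\sum_I[f_I]_\ka^p\Big)^{1/p}.
\]

\begin{lem}\label{lem:cap}
(a) Summing over the dyadic caps of all sizes, $\sum_\ka[f]_\ka^p\lec\|f\|_2^p$.

(b) A step wave with directions in $\ka$ and $[u]_\ka\le1$ can be written as
\[
 u=C\sum_{k,i\ge0}(\ell/\ga)^{1/2-1/p}u_{k,i},\qquad(\ell,\ga)=(2^{kp},2^{-iq}),
\]
with $u_{k,i}$ of type $\ell$ and density $\ga$. A $U^p$ atom has a similar expansion in $k$ alone, with coefficients $\ell^{1/2-1/p}$ and unchanged Fourier supports.
\end{lem}
\begin{proof}
(a) Let $\|\Phi_f\|_2=1$ and let $M^q$ be the dyadic maximal function of $\Phi_f^q$, so that $\|M\|_2\lec1$. On $\ka$ we have $|\ka|^{-1/2}[f]_\ka\le\min(M,|\ka|^{-1/2})$. Hence the sum is at most
\[
 \int_{S^2}\sum_{\ka\ni\om'}|\ka|^{p/2-1}\min(M(\om'),|\ka|^{-1/2})^p\,d\om'\lec\int_{S^2}M^2.
\]

(b) There are at most $2^{kp}$ steps with $2^{-k}<[f_I]_\ka\le2^{1-k}$. Split each of them according to $\Phi_{f_I}\sim2^i|\ka|^{-1/2}[f_I]_\ka$, with all lower values included in $i=0$. The $i$-th part has angular measure $O(2^{-iq}|\ka|)$ and norm $O(2^{-k}2^{i(1-q/2)})$. For an atom, group the steps by the size of $\|f_I\|_2$.
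\end{proof}

Thus a fixed power gain in $\ga/\ell$ gives an estimate in terms of $[u]_\ka$ once $p$ is close enough to $2$. Below, $\vartheta>0$ is a small constant depending only on $s$, and $p$ is chosen after $\vartheta$.

\subsection{One small Klein-Gordon frequency}
We show that Case II, which consists of $O(1)$ pairs of cubes, can be put into $A_\la$. It suffices to prove, for $U^p$ atoms $u_j$ with frequencies in $\cC_j$, that
\EQ{\label{II}\Big|\int u_1u_2\overline{u_3}\,dtdx\Big|\lec\al^{1/4}\la^{1/2}.}
For a given Whitney product let
\[
 \beta(f)=\sup_B|B|^{-1/2}\int_B|\hat f|,\qquad\beta(u_2)=\max_I\beta(f_I),
\]
where $B$ runs over the boxes with sides $b^2/\la,b,b$ whose first side is parallel to $\om$.

Let $T=N/b^2$. For free waves with data $f_j$ of norm at most one and frequencies in $\cT_j$, we claim that
\EQ{\label{short}\Big|\int_{I\times\R^3}u_1u_2\overline{u_3}\Big|\lec\al^3\la^{1/2}\beta(f_2)^{1/2}\qquad\text{if }|I|\le T.}
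The left side is controlled by
\[
 T\iint\LR{T\Omega}^{-1}|\hat f_1(\xi_1)\hat f_2(\xi_3-\xi_1)\hat f_3(\xi_3)|\,d\xi_1d\xi_3.
\]
Slice by $r_j=|\xi_j|\in[k_j,k_j+1)b^2/\la$ for $j=1,3$. Then $\xi_3-\xi_1\in B_{k_3-k_1}$, where
\[
 B_k=\{\xi:|\xi\cdot\om-kb^2/\la|\le Cb^2/\la,\ |\xi\wedge\om|\le Cb\}.
\]
These sets have bounded overlap. So the sequence $|B_k|^{-1/2}\int_{B_k}|\hat f_2|$ is $O(1)$ in $\ell^2$, and hence $O(\beta(f_2)^{1/2})$ in $\ell^4$. Moreover,
\[
 \Omega=\LR{r_1}+\LR{r_3-r_1}-\al r_3+O(1/T).
\]
As $c_0$ is small, both partial derivatives of the main term have size between $c/\al$ and $2\al$. Thus the supremum of $\LR{T\Omega}^{-1}$ on a pair of slices is $O(\al^2)$ in $\ell^{4/3}$ with respect to either index. Young's inequality on each pair of slices and Schur's test give the bound $T|B_0|^{1/2}\al^2\beta(f_2)^{1/2}$, which is \eqref{short}.

Now take step waves as in Lemma \ref{lem:gain}, with $\ell=\max\ell_j$ and $\ga=\min\ga_j$. Divide $\R$ into intervals $I$ of length $T$, and let $\la^{1/2}T_I$ denote the left side of \eqref{short}. Then $T_I\lec\al^3\ell\beta(u_2)^{1/2}$. Also $\sum T_I^s\lec\sum T_z^s\lec1$, since each $q_z$ meets $O(1)$ intervals. Together with Lemma \ref{lem:gain}, this gives
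\begin{align*}
 \la^{-1/2}\Big|\int u_1u_2\overline{u_3}\Big|
 &\lec\min\big(1,\ \ga^{1/2},\ \al^2\ell^{-1/2},\ \al^3\ell\beta(u_2)^{1/2}\big)^{1-s}\\
 &\lec\al^{1/4}\big(\beta(u_2)\ga/\ell\big)^\vartheta.
\end{align*}
By Lemma \ref{lem:cap}(b), the product $\ka\times\ka'$ contributes to \eqref{II} at most
\EQ{\label{IIk}C\al^{1/4}\la^{1/2}[u_1]_\ka[u_3]_{\ka'}\,\beta(u_2)^\vartheta.}

It remains to sum. Choose one box for each Whitney product. For two of them, with scales $\te'\le\te$ and directions $\om',\om$, we have
\[
 \frac{|B\cap B'|}{|B|^{1/2}|B'|^{1/2}}\lec\frac{\te'^2}{\te^2}\min\Big(1,\frac{\te^2}{\te'|\om\wedge\om'|}\Big)\lec\frac{\te'}{\te+|\om\wedge\om'|}.
\]
At scale $\te$, a cap of radius $\phi\ge\te$ contains the directions of $O(\phi^2/\te^2)$ products. So the rows of this Gram matrix are bounded in $\ell^3$, and by Young's inequality it maps $\ell^{6/5}$ to $\ell^6$. By $TT^*$, the sum of $\beta(f)^6$ over all products is $O(\|f\|_2^6)$. Hence $\sum\beta(u_2)^6\lec1$ for an atom. Lemma \ref{lem:cap}(a) and H\"older's inequality now sum \eqref{IIk}, provided that $2/p+\vartheta/6\ge1$. This proves \eqref{II}.

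\subsection{Comparable Klein-Gordon frequencies}
We define $B_\la$ as the sum of the terms in Case I, and prove \eqref{typeB}. We may assume that all inputs are $U^p$ atoms. Write $B_\la=P_\la\sum_\iota F_\iota$, where $\iota$ specifies a pair of cubes and a Whitney product, and $F_\iota=u_{1,\iota}u_{2,\iota}$ is the product of the localized inputs. Put $a_\iota=[u_{1,\iota}]_\ka[u_{2,\iota}]_{\ka'}$. By Lemma \ref{lem:cap}(a),
\EQ{\label{ap}\|a_\iota\|_{\ell^{p/2}}\lec1.}
We use the same notation for the pieces of $B_\la'$.

The spatial frequencies of $F_\iota$ lie in the middle half of the sector
\[
 \Gamma_\iota=\{\xi:\big||\xi|-|\xi_3^0|\big|\le C\de\la,\ \angle(\xi,\xi_3^0)\le C\de b/\la\}.
\]
Two pieces interact only if their sectors meet. Consider such a pair $\iota,\iota'$, with parameters $b'\le b$. If the constant in the definition of the tubes is large enough, then $\Gamma_{\iota'}$ lies in the tube $\cT_3$ of $\iota$. Relative to $\iota$, it has density $O((\al b'/b)^2)$. Put
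\[
 k_{\iota\iota'}=\min(1,\al b'/b)^\vartheta,\qquad T'=\frac\la{\al b'^2}\gtrsim\frac N{(\al b)^2}.
\]
Lemmas \ref{lem:gain} and \ref{lem:cap}(b) give two estimates for sound waves $W$ with frequencies in $\Gamma_{\iota'}$. If $W$ is an $\ell^2$-valued free wave of norm one, or a $U^2$ atom, then
\EQ{\label{Ia}\int|F_\iota||W|\,dtdx\lec\la^{1/2}k_{\iota\iota'}a_\iota.}
If $W$ is a $U^p$ atom whose steps have length at least $T'$, then
\EQ{\label{Ib}\int|F_\iota||W|\,dtdx\lec\al^{1/4}\la^{1/2}k_{\iota\iota'}a_\iota.}
Both apply also to $F_{\iota'}$, with $k_{\iota'\iota'}=1$.

By duality, \eqref{Ia} implies for any family of disjoint intervals that
\EQ{\label{var}
 \sum_I\Big|\Big\langle\int_Ie^{-it\al D}P_\la F_{\iota'}\,dt,\int_Ie^{-it\al D}P_\la F_\iota\,dt\Big\rangle\Big|\lec\la k_{\iota\iota'}a_\iota a_{\iota'}.}
We claim that also
\EQ{\label{pair}|\LR{\cI_wP_\la^2F_{\iota'},F_\iota}_{t,x}|\lec\al^{1/4}\la k_{\iota\iota'}a_\iota a_{\iota'}.}
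Let $t_*$ be the largest multiple of $T'$ not exceeding $t$, and split the Duhamel integral at $t_*$.

The integral over $(-\I,t_*)$ is a free wave between consecutive multiples of $T'$. By \eqref{Ia}, its $V^2_w$ norm is $O(\la^{1/2}a_{\iota'})$. Expand it into $U^p$ atoms on a bounded interval containing the time support of $F_\iota$. Sampling the atoms at $t_*$, we may assume that they jump only at multiples of $T'$. Then \eqref{Ib} bounds this part of \eqref{pair}.

For the integral over $(t_*,t)$, let $\om'$ be the axis of $\Gamma_{\iota'}$, and let $x_\perp$ be coordinates orthogonal to it. Tile $\R^{1+3}$ by the lattice translates $P$ of
\[
 \{(t,x):0\le t<T',\ 0\le\la(x\cdot\om'+\al t)<1,\ b'x_\perp\in[0,1)^2\}.
\]
For $|t|\le T'$, the phase $\al t(|\xi|-\om'\cdot\xi)$ has bounded derivatives after $\Gamma_{\iota'}$ is rescaled to unit size. So the kernel of $e^{it\al D}P_\la^2$, smoothly localized to $\Gamma_{\iota'}$, is $O(|\Gamma_{\iota'}|)$ and decays rapidly in the lattice coordinates. By Schur's test, this part of \eqref{pair} is controlled by
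\EQ{\label{plank}|\Gamma_{\iota'}|\Big(\sum_P\|F_\iota\|_{L^1(P)}^2\Big)^{1/2}\Big(\sum_P\|F_{\iota'}\|_{L^1(P)}^2\Big)^{1/2}.}
A translate $\phi_P$ of the free wave with Fourier data $|\Gamma_{\iota'}|^{-1/2}1_{\Gamma_{\iota'}}$ satisfies $|\phi_P|\gtrsim|\Gamma_{\iota'}|^{1/2}$ on $P$. Apply \eqref{Ia} to $W=(d_P\phi_P)_P$, with an arbitrary unit vector $(d_P)\in\ell^2$. This bounds \eqref{plank} by $C\la k_{\iota\iota'}a_\iota a_{\iota'}$ and proves \eqref{pair}. The proof applies equally to the advanced integral, so \eqref{pair} also holds with $\iota$ and $\iota'$ exchanged.

Extend $k_{\iota\iota'}$ symmetrically, and by zero when the sectors are disjoint. A sector with parameter $b$ meets $O(\al^5\max(1,b/b')^2)$ sectors with a given parameter $b'$. Indeed, there are $O(\al^3)$ pairs of cubes, and the caps have size $\gtrsim b'/(\al\la)$ and lie within $O((b+b')/\la)$ of the axis, up to sign. Therefore $\sum_{\iota'}k_{\iota\iota'}^r\lec\al^7$ whenever $r\vartheta\ge3$.

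Define $r$ by $1/r=2-4/p$, and take $p$ so close to $2$ that $r\ge\max(3/\vartheta,28)$. Young's inequality and \eqref{ap} give
\[
 \sum_{\iota,\iota'}k_{\iota\iota'}a_\iota a_{\iota'}\lec\al^{1/4}.
\]
Summing \eqref{var} and \eqref{pair}, we obtain \eqref{typeB}. The proof of Proposition \ref{prop:main} is complete. \qed

\section{Concentration-compactness procedure}

\subsection{Small data and approximation}\label{sec:approx}
Let $X(I)$ be the space of continuous functions in $V^2_+$ on $I$. By a \emph{solution} we mean a solution of \eqref{sys} with $\cU\in X(I)$ for every compact interval $I$ in its domain. This class contains the solutions in Bourgain spaces with modulation index above $1/2$.

Let $I=[t_0,t_1]$; negative times are handled by time reversal. Let $\cI$ be the Klein-Gordon Duhamel integral from $t_0$. For $\cU\in X(I)$ put $u=\LR D^{-1}\operatorname{Re}\cU$ and
\[
 \cM[\cU]=e^{i(t-t_0)\al D}\cM(t_0)+2\cI_w(u\operatorname{Im}\cU),\qquad\cR(\cU)=\cI(u\operatorname{Re}\cM[\cU]).
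\]
Then \eqref{sys} is equivalent to
\EQ{\label{fix}\cU=e^{i(t-t_0)\LR D}\cU(t_0)-i\cI(u^3)-i\cR(\cU).}
By \eqref{str}, $\|u\|_{L^3L^6}\lec\|\cU\|_X$, and $\cI$ maps $L^1L^2$ into $X$. Suppose that $\|\cM(t_0)\|_2$, $\|\cU\|_X$ and $\|\cU'\|_X$ are at most $a$. Testing with $U^2$ atoms of bounded frequency, we get from Proposition \ref{prop:main}
\EQ{\label{R}\|\cR(\cU)-\cR(\cU')\|_X\lec\al^{-1/4}(a+a^2)\|\cU-\cU'\|_X,}
together with a bound for $\cM[\cU]$ in $V^2_w$. The functions $\cR(\cU)$ and $\cM[\cU]$ are continuous in $L^2$, being weakly continuous with finite $2$-variation.

Three consequences will be used.

\emph{Uniqueness.} The $2$-variation of a function in $X$ tends to zero on shrinking intervals \cite[Chapter 5]{FV}, and so does $\|u\|_{L^3L^6}$. Hence \eqref{R} gives local uniqueness for data of size $a$ whenever $\al^{-1/4}(a+a^2)$ is small. This covers Theorems \ref{thm:large} and \ref{thm:small}.

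\emph{Conservation of energy.} Apply the energy identity to each equation in \eqref{sys}, with a partial sum of the Littlewood-Paley decomposition inserted, and pass to the limit. The increments of $J(u)+\frac12\|\dot u\|_2^2$ and of $-\frac14\|\cM\|_2^2$ are both the sum of the dyadic series for $\int mu\dot u\,dtdx$, taken in different orders. This series converges absolutely, so $E$ is conserved.

\emph{Scattering.} If $\|\cU\|_{X([0,\I))}<\I$, then $e^{-it\LR D}\cU$ and $e^{-it\al D}\cM$ converge in $L^2$. It follows that $\|u(t)\|_4\to0$, and so the solution scatters.

\begin{proof}[Proof of Theorem \ref{thm:small}]
For small data the right side of \eqref{fix} is a contraction on a small ball of $X(I)$, uniformly in $I$ and in $\al\ge\al_1$. Thus the solution is global and belongs to $X(\R)$.
\end{proof}

For large $\al$ we compare \eqref{KGZ} with
\EQ{\label{NLKG}\ddot v-\Delta v+v=v^3,\qquad\cV:=\LR Dv-i\dot v.}

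\begin{lem}\label{lem:app}
For each $B$ there are $\al(B)$ and $C(B)$ with the following property. Let $\al\ge\al(B)$, and let data in $\K$ be given at an endpoint $t_0$ of an interval $I$. Suppose that the solution of \eqref{NLKG} with $\cV(t_0)=\cU(t_0)$ satisfies $\|v\|_{L^3(I;L^6)}\le B$. Then the solution of \eqref{KGZ} exists on $I$, and
\[
 \|\cU\|_{X(I)}\le C(B),\qquad\|\cU-\cV\|_{X(I)}\le C(B)\al^{-1/4}.
\]
\end{lem}
\begin{proof}
We may assume that $I$ is compact. By \eqref{bd}, $\|\cV\|_X\lec1+B^3$. With $\cZ=\cU-\cV$ and $z=u-v$, equation \eqref{fix} reads
\[
 \cZ+3i\cI(v^2z)=-i\cI(3vz^2+z^3)-i\cR(\cV+\cZ).
\]
Divide $I$ into $O(1+B^3)$ intervals on which $\|v\|_{L^3L^6}$ is small. This shows that the real linear operator on the left has an inverse on $X(I)$ of norm at most $C(B)$. By \eqref{R}, for large $\al$ we obtain a contraction on a ball of radius $C(B)\al^{-1/4}$.
\end{proof}

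By \eqref{bd} and the local theory of \eqref{NLKG}, this lemma with $B=1$ gives a uniform existence time in $\K$. By Lemma \ref{lem:var} and uniqueness, $\K$ is invariant. Hence, for large $\al$, all solutions starting in $\K$ are global and stay in $\K$.

\subsection{Solutions that do not scatter}
We use three known facts on non-radial solutions of \eqref{NLKG}, whose energy is $J(v)+\frac12\|\dot v\|_2^2$.

(i) Solutions with energy less than $J(Q)$ and $K_0\ge0$ are global and belong to $L^3(\R;L^6)$ \cite{IMN}.

(ii) A global solution with energy $J(Q)$ which scatters in neither time direction is a translate of $\pm Q$ \cite[Theorems 1.1 and 1.2]{NS}. (Nonzero momentum is reduced there to lower energy by a Lorentz transform.)

(iii) Along a subsequence, a bounded sequence of data $\cV_k(0)$ is a sum of profiles $e^{-it_k^j\LR D}\fy^j(\cdot-x_k^j)$ and a remainder, where $t_k^j=0$ or $|t_k^j|\to\I$. The squared $L^2$ norm and the energy decouple asymptotically. If all the nonlinear profiles belong to $L^3(\R;L^6)$, then the solutions $v_k$ are bounded in this space for large $k$. Also, finiteness of the $L^3L^6$ norm on a half-line is stable under small changes of the data, with locally uniform bounds. See \cite{IMN} and \cite[Chapter 2]{NSb}.

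\begin{lem}\label{lem:trap}
For each $\e>0$ the following holds when $\al$ is large enough. If a solution of \eqref{KGZ} in $\K$ does not scatter as $t\to\I$, then for all large $t$
\EQ{\label{trap}K_0(u(t))\le\e,\qquad\|u(t)\|_4^4\ge J(Q).}
\end{lem}
\begin{proof}
Suppose not, and take counterexamples $u_k$ with $\al_k\to\I$. Since $\|\cU_k\|_{X([0,\I))}=\I$, we can choose times $t_k$ at which \eqref{trap} fails and
\[
 \|\cU_k\|_{X([0,t_k])}\ge k,\qquad\|\cU_k\|_{X([t_k,\I))}=\I.
\]
Let $v_k$ solve \eqref{NLKG} with $\cV_k(0)=\cU_k(t_k)$. By \eqref{en} its energy is at most $J(Q)$, and it is global by Lemma \ref{lem:var} with $\cM=0$. By Lemma \ref{lem:app}, its $L^3L^6$ norms on both half-lines tend to infinity.

We now argue as in Kenig and Merle \cite{KM}, using (iii). Since $\|\cV_k(0)\|_2^2\le4J(Q)$, inequality \eqref{sob} shows that the energy of each profile, and of the remainder, is at least a quarter of its squared norm, up to $o(1)$. It also shows that $K_0\ge0$ for each nonlinear profile. By (i) and (iii), some nonlinear profile must have energy $J(Q)$. All other terms then tend to zero in $L^2$.

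The time shifts of this profile cannot diverge, since otherwise $v_k$ would be small in $L^3L^6$ on one half-line. Thus $\cV_k(0)$ converges in $L^2$ up to translations. The limit solution is global by Lemma \ref{lem:var}, and by stability it scatters in neither direction. By (ii), $u_k(t_k)\to\pm Q$ in $H^1$ up to translations. So \eqref{trap} holds at $t_k$ for large $k$, a contradiction.
\end{proof}

\section{Rigidity Theorem}
It remains to identify the solutions that satisfy \eqref{trap}.

\begin{thm}[Rigidity]\label{thm:rig}
There is an absolute $\e>0$ with the following property. Let $\al\ge1$, and let a solution in $\K$ with conserved energy satisfy \eqref{trap} for all $t\ge T$. Then $E=J(Q)$, and as $t\to\I$ the solution converges in $\cH$ to a translate of $(\pm Q,0,Q^2,0)$.
\end{thm}
\begin{proof}
{\bf Step 1:} Monotonicity.

By \eqref{gap} and \eqref{trap},
\EQ{\label{ctrl}(J(Q)-E)^{1/2}+\|\dot u\|_2+\|\cM\|_2\lec K_0(u)\qquad(t\ge T).}
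The last term in \eqref{vir} is $O(\al^{-1}\|\cM\|_2\|u\|_3\|\dot u\|_2)$. Hence, for small $\e$,
\[
 Y'\le-K_0(u)+CK_0(u)^2\le-\tfrac12K_0(u).
\]
Since $Y$ is bounded by \eqref{bd}, we get $\int_T^\I K_0(u)dt<\I$. Then \eqref{ctrl} forces $E=J(Q)$ and $\int_T^\I\|\dot u\|_2dt<\I$.

{\bf Step 2:} Convergence.

It follows that $u(t)$ has a limit $\fy$ in $L^2$. By \eqref{bd}, the convergence also holds in $L^4$ and weakly in $H^1$. Along a sequence of times with $K_0(u)\to0$, we have $J(u)\to J(Q)$ by \eqref{gap}. Since $J(u)=\frac12K_0(u)+\frac14\|u\|_4^4$, this gives $\|\fy\|_4^4=4J(Q)$.

Now \eqref{sob} and \eqref{bd} yield $\|\fy\|_{H^1}^2=4J(Q)$, so $\fy$ is a translate of $\pm Q$. Using \eqref{bd} again, we see that $u(t)\to\fy$ strongly in $H^1$, and that $\dot u$ and $\cM$ tend to zero in $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:large}]
Take $\e$ from Theorem \ref{thm:rig}, and then $\al_0$ from Lemma \ref{lem:trap}. The data lie in $\K$, so the solution is global and unique. If it does not scatter as $t\to\I$, then $E=J(Q)$ and it converges to a translate of $(\pm Q,Q^2)$. Time reversal gives the same alternative as $t\to-\I$.
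\end{proof}

\end{document}
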